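\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\pa}{\partial}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\ba}{\mathbf a}
\newcommand{\bV}{\mathbf V}
\newcommand{\bR}{\mathbf R}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[2]{\medskip\noindent{\bf step #1} #2\par\smallskip}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1}\par\smallskip}

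\title[Stable two bubble blow up]{Stable two bubble blow up for the radial mass critical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider radial solutions to the 2-dimensional focusing cubic NLS $i\pa_tu+\Delta u+|u|^2u=0$. The only known stable singularity for this equation is the log-log blow up, which concentrates the mass of exactly one ground state. We show that there is another one. There is an open set of radial $H^2$ data, with mass slightly above twice that of the ground state, whose solutions blow up in finite time as the sum of two concentric ground states of very different widths, and put at least twice the ground state mass into the singularity. In particular, log-log blow up is not generic among radial blow up solutions. The narrow bubble has slightly subcritical mass and is held together by the wide one.
\end{abstract}

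\maketitle

\section{Introduction}

This paper is about stable singularity formation for the mass critical nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
i\pa_tu+\Delta u+|u|^2u=0,\quad (t,x)\in[0,T)\times\RR^2,\qquad u(0)=u_0 .
\end{equation}
The problem is locally well posed in $H^1$ and in $H^2$, and a finite maximal time $T$ forces $\|\nabla u(t)\|_{L^2}\to\infty$, see \cite{Caz}. The mass and the energy
$$M(u)=\int|u|^2,\qquad E(u)=\frac12\int|\nabla u|^2-\frac14\int|u|^4$$
are conserved. Let $Q$ be the positive radial $H^1$ solution to $\Delta Q-Q+Q^3=0$. By \cite{W1},
\begin{equation}\label{GN}
E(f)\ge\frac12\|\nabla f\|_{L^2}^2\Big(1-\frac{M(f)}{M(Q)}\Big),
\end{equation}
so that blow up requires $M(u_0)\ge M(Q)$. We ask which singularities survive a small perturbation of the data.

\subsection{Mass close to the threshold}

At mass $M(Q)$, Merle \cite{M1} showed that the pseudo conformal image of $e^{it}Q$ is the only finite time blow up solution, up to symmetries. Rapha\"el and Szeftel \cite{RS} proved existence and uniqueness of minimal blow up solutions for the nonlinearity $k(x)|u|^2u$, where this symmetry is lost. Their work shows how sensitive a bubble of critical mass is to a weak influence of its environment. Minimal solutions are unstable.

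Slightly above $M(Q)$, stable blow up was described by Merle and Rapha\"el \cite{MR1,MR2,MR3,MR4,R}, after the work of Perelman \cite{P} in dimension one. For an open set of data, which contains all those of negative energy in this range of masses,
\begin{equation}\label{loglog}
u(t)-\frac{e^{i\gamma(t)}}{\la(t)}Q\Big(\frac{x-x(t)}{\la(t)}\Big)\to u^*\ \text{ in }L^2,\qquad \la(t)\sim\sqrt{\frac{2\pi(T-t)}{\log|\log(T-t)|}} .
\end{equation}
Thus the singularity absorbs exactly the mass $M(Q)$.

\subsection{Large mass}

Two general results are now available. Kwak and Kwon \cite{KK} excluded the self similar rate, and obtained a log-log bound in the radial case. Zhang \cite{Z} proved that at the blow up time the mass concentrates at finitely many points, each of which carries at least $M(Q)$. Neither result says what happens at one such point.

Solutions with one bubble at each of several points were built in \cite{M2,Fan}. Martel and Rapha\"el \cite{MaR} found nonradial solutions in which several ground states collide at one point. They observe that their solutions are unstable, and raise the problem of finding {\it stable} blow up with strongly interacting bubbles. The alternative is that \eqref{loglog} is the generic singularity at any mass. We show that this alternative is false for radial solutions.

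\subsection{Statement of the result}

\begin{theorem}[Stable two bubble blow up]\label{main}
There are universal constants $c,C,\alpha^*>0$ with the following property. For $0<\alpha<\alpha^*$ there is a nonempty open subset $\mathcal O$ of $H^2_{rad}(\RR^2)$, on which
$$2M(Q)<M(u_0)<2M(Q)+\alpha,\qquad E(u_0)<0,$$
such that for every $u_0\in\mathcal O$ the solution to \eqref{nls} blows up at a finite time $T$ and satisfies:

{\em 1. Two bubble structure}: for all $t\in[0,T)$,
$$u(t,x)=\frac{e^{i\gamma(t)}}{\la(t)}Q\Big(\frac x{\la(t)}\Big)+\frac{e^{i\vartheta(t)}}{\mu(t)}Q\Big(\frac x{\mu(t)}\Big)+\tilde u(t,x),\qquad \|\tilde u\|_{L^2}^2+\mu^2\|\nabla\tilde u\|_{L^2}^2\le C\alpha .$$

{\em 2. Both bubbles collapse, at separated scales}: for all $t\in[0,T)$,
$$0<\la(t)\le e^{-c/\alpha}\mu(t),\qquad \mu(t)\le C\sqrt{T-t}.$$

{\em 3. Concentration of twice the critical mass}: for every $R>0$,
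$$\liminf_{t\to T}\int_{|x|\le R}|u(t,x)|^2dx\ge 2M(Q).$$
\end{theorem}

The third property is incompatible with \eqref{loglog}. Hence:

\begin{corollary}
The data whose solution is either global or blows up according to \eqref{loglog} are not dense in $H^2_{rad}(\RR^2)$.
\end{corollary}

\noindent{\bf Comments on Theorem \ref{main}}

\smallskip
{\it 1. The spectral input}: Like the log-log theory, the proof uses the Spectral Property of Merle and Rapha\"el, recalled in \eqref{spec}. Its published proof in dimension two \cite{FMR} is numerically assisted. We use it only in Lemma \ref{liouville}, and we need no other numerical fact.

\smallskip
{\it 2. The role of the critical mass}: The narrow bubble is a small deformation of a minimal mass solution, and its environment is the wide bubble rather than a coefficient $k(x)$ as in \cite{RS}. Its effective mass stays {\it below} $M(Q)$, by an amount comparable to $(\la/\mu)^2|\log(\la/\mu)|^{-2}$. Alone, it would disperse. No parameter has to be tuned, because $\la$ adjusts itself to the mass deficit.

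\smallskip
{\it 3. What is not proved}: We do not determine the exact rates. A formal computation suggests that a slow transfer of mass to the narrow bubble, of the type studied in \cite{SW}, gives $\la/\mu\to0$, that $\mu$ follows the log-log law, and that the concentrated mass is exactly $2M(Q)$. We only prove an upper bound on this transfer. We also expect that a nonradial perturbation can push the narrow bubble off the centre, so that some symmetry should be necessary.

\smallskip
{\it 4. Connection to previous works}: Concentric bubbles are known for energy critical equations \cite{Je,dPMW,HK}, as special solutions or as families of positive codimension. We know of no earlier open set of such solutions for \eqref{nls}. Our modulation analysis in conformal variables follows \cite{MR1,RS}, and reduced equations of the type \eqref{formal} below are familiar from the formal theory in \cite{FP}. The use of the Spectral Property to exclude eigenvalues and resonances is taken from \cite{MS}. The localized virial estimate is that of \cite{OT}; see also \cite{Z} for its time integrated form. Gaining regularity by following incoming waves back in time is in the spirit of \cite{KTV}. Volterra equations with a logarithmic kernel are standard for point interactions in the plane \cite{CCT}.

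\subsection{Strategy of the proof}

Write $u$ as a ground state of scale $\la$ plus a remainder $w$ of scale $\mu\gg\la$, and let $h=\la/\mu$, $L=|\log h|$.

\step{1}{The formal law.}
The narrow bubble sees $w$ as a wave of zero frequency. In dimension two it acts on such a wave like a small obstacle: $w\approx q\log(|x|/\la)$ for $\la\ll|x|\ll\mu$, with a {\it charge} $|q|\approx Q(0)/(\mu L)$. This costs an energy of order $1/(\mu^2L)$. If $\delta$ is the mass deficit of the narrow bubble, then
\begin{equation}\label{formal}
\sigma\la_{tt}\approx\frac{\delta}{\la^3}-\frac{\pi|q|^2}{\la},\qquad\sigma=\frac14\|yQ\|_{L^2}^2 .
\end{equation}
For $\delta>0$ there is an equilibrium $\pi\la^2|q|^2=\delta$ at the bottom of a potential well.

\step{2}{Energy trapping.}
Since $E(u_0)<0$, the interaction energy must be paid for by the excess of mass. This gives $L\gtrsim1/\alpha$, so that the bubbles cannot merge. The virial identity gives $T<\infty$. The whole difficulty is to show that the narrow bubble does not collapse first, on its own.

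\step{3}{Slaving of the radiation and control of $\delta$.}
Using $E(u_0)<0$ again, we show that the field arriving at the origin is more regular than $H^1$ at the scale $\mu$. The bound is uniform up to $T$ and needs no information on the law of $\mu$. A linear estimate then shows that near the narrow bubble, $w$ is determined by $q$ to high accuracy. A normal form gives that $\log\delta$ changes by $O(1)$ in a time of order $\mu^2$.

\step{4}{Damping.}
The charge solves a Volterra equation coupled to \eqref{formal}. Its memory term damps the oscillations of $\la$ in the well. Hence $\la$ stays at equilibrium, and can vanish only when $\mu$ does.

\medskip
Section \ref{seclin} treats the linearized flow. Section \ref{secboot} defines the data and the bootstrap, and proves the energy trapping. Sections \ref{secin} and \ref{secinner} carry out step 3. Section \ref{secdamp} proves the damping and the theorem.

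\medskip
\noindent{\bf Notations} All functions are radial and $r$ is the radial variable. We let $(f,g)=\int_{\RR^2}fg$, without conjugation, $\La f=f+y\cdot\nabla f$, and $f=f_1+if_2$ with $f_1,f_2$ real. The spaces $X_\pm$ have norms $\|f\|_\pm=\|e^{\pm|y|/4}f\|_{L^2}$. We also let
$$\|f\|_Y^2=\int|\nabla f|^2(|x|^{1/2}+|x|^2)\,dx .$$
We often use the radial bounds $r|f(r)|^2\lesssim\|f\|_{L^2}\|\nabla f\|_{L^2(|x|\ge r)}$ and $|f(r)|^2\lesssim(1+|\log r|)\|f\|_{H^1}^2$. They imply
\begin{equation}\label{Ybound}
\||f|^2f\|_Y\lesssim\|f\|_{H^1}^3 .
\end{equation}

\section{The linearized flow}\label{seclin}

\subsection{The threshold solution}

Let
$$Vf=2Q^2f+Q^2\bar f,\qquad\cL f=i(\Delta-1+V)f=L_-f_2-iL_+f_1,$$
where $L_+=-\Delta+1-3Q^2$ and $L_-=-\Delta+1-Q^2$. We recall from \cite{W2,RS} that
$$L_-Q=0,\quad L_+\La Q=-2Q,\quad L_-(|y|^2Q)=-4\La Q,\quad L_+\rho=|y|^2Q,$$
$$(Q,\La Q)=0,\qquad(|y|^2Q,\La Q)=-4\sigma,\qquad(\rho,Q)=2\sigma,$$
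where all these functions are $O(\langle y\rangle^Ce^{-|y|})$, and that
\begin{equation}\label{coer}
(L_+f_1,f_1)+(L_-f_2,f_2)\ge c\|f\|_{H^1}^2-C\big[(f_1,Q)^2+(f_1,|y|^2Q)^2+(f_2,\rho)^2\big].
\end{equation}
Let $\Pi:X_-\to X_+$ be the real linear projection onto the span of $iQ,\La Q,i|y|^2Q,\rho$ with kernel
$$\{(f_1,Q)=(f_1,|y|^2Q)=(f_2,\La Q)=(f_2,\rho)=0\}.$$
It commutes with $\cL$, and $\cL^4\Pi=0$. For radial functions, the Spectral Property \cite{MR1,FMR} reads as follows: if $f\in H^1$ and $(f_1,Q)=(f_1,\La Q)=(f_2,\La Q)=(f_2,\La^2Q)=0$, then
\begin{equation}\label{spec}
H(f):=\int|\nabla f|^2+\int Q\,y\cdot\nabla Q\,(3f_1^2+f_2^2)\ge c\int\big(|\nabla f|^2+|f|^2e^{-2|y|}\big).
\end{equation}
By logarithmic cut offs, \eqref{spec} extends to bounded $f$ with $\nabla f\in L^2$.

\begin{lemma}\label{liouville}
Let $f$ be a smooth bounded solution to $f_s=\cL f$, periodic in $s$, with $\Pi f=0$ and $|\nabla f|\lesssim e^{-c|y|}$. Then $f=0$.
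\end{lemma}

\pf{Lemma \ref{liouville}}
Since $(Q,\La^2Q)\neq0$, there are real periodic functions $\nu_1,\nu_2$ such that $g=f+\nu_1\La Q+i\nu_2Q$ satisfies $(g_1,\La Q)=(g_2,\La^2Q)=0$. Since $(Q,\La Q)=0$, \eqref{spec} applies to $g$. We have $g_s=\cL g+\nu_1'\La Q+i(\nu_2'-2\nu_1)Q$, and the virial identity gives
$$\frac d{ds}\Im\int\bar g\,y\cdot\nabla g=2H(g)-2\nu_1'(g_2,\La^2Q)+2(\nu_2'-2\nu_1)(g_1,\La Q)=2H(g).$$
It is justified by cutting off the vector field $y$, because each error term contains a factor $\nabla g$ or $Q$. Integration over a period gives $g=0$. Hence $f=\Pi f=0$. \qed

\medskip
Let $\mathsf R(k)=(\Delta+k^2)^{-1}$ be the operator with kernel $-\frac i4H_0^{(1)}(k|y-y'|)$, for $\Im k\ge0$, $k\ne0$. As a Hilbert--Schmidt operator from $X_+$ to $X_-$, it is continuous in $k$ and tends to $0$ as $|k|\to\infty$. Near $k=0$,
\begin{equation}\label{resexp}
\mathsf R(k)=\Gamma+\Big(\frac{\log k}{2\pi}+c_*\Big)(\cdot,1)1+O\big(|k|^2|\log|k||\big),
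\end{equation}
where $c_*\in\CC$ and $\Gamma$ has kernel $\frac1{2\pi}\log|y-y'|$.

We remove the generalized kernel of $\cL$ by setting $\tilde V=V+i\Pi$, so that $i(\Delta-1+\tilde V)=\cL-\Pi$. Let $\bV:X_-^2\to X_+^2$ be the complex linear operator with $\bV(f,\bar f)=(\tilde Vf,\overline{\tilde Vf})$. For $\Re\zeta>0$ let $k_\pm^2=\pm i\zeta-1$, $\Im k_\pm>0$, and
$$\bR(\zeta)=\mathrm{diag}\big(\mathsf R(k_+),\mathsf R(k_-)\big).$$
We extend $\bR$ by continuity to $\Re\zeta=0$, $\zeta\ne\pm i$. At the threshold $\zeta=-i$ we use the Fredholm operator of index one
$$\mathcal T:X_-^2\times\CC\to X_-^2,\qquad\mathcal T(\ba,c)=\ba+\mathrm{diag}\big(\Gamma,\mathsf R(i\sqrt2)\big)\bV\ba-(c,0).$$

\begin{lemma}[Threshold solution]\label{threshold}
{\em 1.} For $\Re\zeta\ge0$, $\zeta\ne\pm i$, the operator $1+\bR(\zeta)\bV$ is invertible on $X_-^2$.

{\em 2.} The kernel of $\mathcal T$ is spanned by one vector $(A,B,c_A)$. The functions $A,B$ are real and smooth, $\Pi(pA+\bar pB)=0$ for all $p\in\CC$, and
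\begin{equation}\label{AB}
\Delta A+2Q^2A+Q^2B=0,\qquad\Delta B-2B+2Q^2B+Q^2A=0 .
\end{equation}
As $r\to\infty$, $A-\log r-c_A$, $B$ and their derivatives are $O(e^{-r})$. Moreover,
\begin{equation}\label{poho}
(Q^2,A^2-B^2)=2(A,B),\qquad 2(Q\La Q,A^2+AB+B^2)-2(B,B)=\pi .
\end{equation}
\end{lemma}

\pf{Lemma \ref{threshold}}
Let $\ba=(a_+,a_-)$ be in the kernel of $1+\bR(\zeta)\bV$, or let $\zeta=-i$ and $\mathcal T(\ba,c)=0$. Then $f=e^{\zeta s}a_++\overline{e^{\zeta s}a_-}$ solves $f_s=(\cL-\Pi)f$. So does the function built from $i\ba$, and $\ba=0$ if both vanish. The equation $(\Pi f)_s=(\cL-1)\Pi f$ has $-1$ as its only characteristic exponent, so $\Pi f=0$. Thus $f_s=\cL f$ and
\begin{equation}\label{apm}
(\Delta+k_\pm^2)a_\pm+2Q^2a_\pm+Q^2a_\mp=0 .
\end{equation}

If $\Re\zeta>0$, then $f\in H^1$ and $f\to0$ as $s\to-\infty$. The left side of \eqref{coer} is conserved, so $f=0$.

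Next let $\zeta=-i\omega$ with $\omega\ge0$; the case $\omega<0$ is symmetric. Then $a_-$ decays exponentially, and so does $a_+$ if $\omega<1$. If $\omega>1$, then $a_+=a_\infty H_0^{(1)}(k_+r)+O(e^{-r})$. By \eqref{apm}, $r\Im(\bar a_+a_+'+\bar a_-a_-')$ is constant, hence zero, and this forces $a_\infty=0$. In both cases Lemma \ref{liouville} gives $f=0$. This proves part 1, by the Fredholm alternative.

If $\omega=1$, then $a_+=a_\infty\log r+c+O(e^{-r})$, and Lemma \ref{liouville} applies when $a_\infty=0$. So $a_\infty$ is injective on $\ker\mathcal T$, which is nontrivial since the index is one. We normalize $a_\infty=1$. The solution is real by uniqueness.

For the first identity in \eqref{poho}, multiply the equations \eqref{AB} by $B$ and $A$ and subtract. For the second, multiply them by $rA'$ and $rB'$, add, and integrate over a large ball. We have $\int\Delta A\,rA'\to\pi$, $\int\Delta B\,rB'\to0$ and $-2\int BrB'\to2(B,B)$. The remaining terms give
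$$\int Q^2r\pa_r(A^2+AB+B^2)=-2(Q\La Q,A^2+AB+B^2).\qed$$

\subsection{Response to a slowly varying field}

Since $B\ne0$ by \eqref{AB}, the functions $1,A,B$ are independent. We fix a real $\varphi\in\mathcal C_c^\infty$ with $(A,\varphi)=(1,\varphi)=1$ and $(B,\varphi)=0$, and let
$$p[f]=(f,\varphi),\qquad\xi[f]=f-p[f]A-\overline{p[f]}B .$$
In the next estimate, the spatially constant field $c$ enters only through its derivative.

\begin{proposition}[Linear slaving]\label{linear}
Let $K_0(\tau)=-ie^{i\tau(\Delta-1)}$. Let $c\in H^1(s_-,s_0)$ with $c(s_-)=0$, $g\in L^2_sX_-$, $G\in L^2_sX_+$, and
$$f(s)=e^{-is}c(s)+g(s)+\int_{s_-}^sK_0(s-s')G(s')\,ds' .$$
Then, with a constant independent of the interval,
$$\int_{s_-}^{s_0}\|\xi[f]\|_-^2\,ds\lesssim\int_{s_-}^{s_0}\big(|c'|^2+\|g\|_-^2+\|G+Vf\|_+^2+\|\Pi f\|_+^2\big)ds .$$
\end{proposition}

\pf{Proposition \ref{linear}}
Take $s_-=0$ and let $\tilde g=G+\tilde Vf$. Extend $c'$, $g$, $\tilde g$ by zero after $s_0$. Extend $f$ by solving the Volterra equation $f=e^{-is}c+g+K_0*(\tilde g-\tilde Vf)$, whose kernel is bounded. For $\Re\zeta$ large, the Laplace transform $\ba$ of $(f,\bar f)$ solves
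$$(1+\bR\bV)\ba=(c_+,c_-)+\mathbf g+\bR\tilde{\mathbf g}.$$
Here $(c_+,c_-)$, $\mathbf g$, $\tilde{\mathbf g}$ are the transforms of $(e^{-is}c,e^{is}\bar c)$, $(g,\bar g)$, $(\tilde g,\bar{\tilde g})$. By Lemma \ref{threshold}, $\ba$ extends analytically to $\Re\zeta>0$. Let
$$\cE=|\zeta+i||c_+|+|\zeta-i||c_-|+\|\mathbf g\|_-+\|\tilde{\mathbf g}\|_+ .$$
The complexification of $\xi[\cdot]$ vanishes on $(A,B)$ and $(B,A)$. By the Paley--Wiener theorem, it is therefore enough to show that the distance from $\ba$ to the span of these two vectors is $O(\cE)$, uniformly in $\Re\zeta>0$.

Away from $\pm i$ we have $\|\ba\|_-\lesssim\cE$, by Lemma \ref{threshold} and since $\bR\to0$ at infinity. By symmetry it remains to treat $\zeta$ near $-i$. Then $k=k_+$ is small and $|k|^2=|\zeta+i|$. Let
$$(G_+,G_-)=\tilde{\mathbf g}-\bV\ba,\qquad\tilde c=c_++\Big(\frac{\log k}{2\pi}+c_*\Big)(G_+,1),\qquad d=\cE+|k|^2|\log|k||\,\|\ba\|_- .$$
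By \eqref{resexp}, $\mathcal T(\ba,\tilde c)=O(d)$. Hence $(\ba,\tilde c)=\nu(A,B,c_A)+O(d)$ for some $\nu\in\CC$. Since $\int\Delta A=2\pi$, we get $(G_+,1)=2\pi\nu+O(d)$. The definition of $\tilde c$ now gives $|\log|k||\,|\nu|\lesssim|c_+|+|\log|k||\,d$. Therefore
$$d\lesssim\cE+|k|^2|c_+|+|k|^2|\log|k||\,d,$$
and $d\lesssim\cE$ for small $k$. \qed

\section{The trapped regime}\label{secboot}

\subsection{Decomposition of the flow}

We write
\begin{equation}\label{decomp}
u(t,x)=\frac{e^{i\gamma-ib|y|^2/4}}{\la}(Q+\e)(s,y),\qquad y=\frac x\la,\qquad s=\int_0^t\frac{dt'}{\la^2},
\end{equation}
\begin{equation}\label{ortho}
(\e_1,|y|^2Q)=(\e_2,\La Q)=(\e_2,\rho)=0 .
\end{equation}
By the implicit function theorem, such a decomposition is stable under small perturbations of $u$, and continues with $\mathcal C^1$ parameters as long as $\|\e\|_-$ is small. Note that $\e$ contains the wide bubble and is not small in $L^2$. It solves
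\begin{equation}\label{eqe}
\e_s=\cL\e+i\cR,\qquad\cR=2Q|\e|^2+Q\e^2+|\e|^2\e-\cM(Q+\e),
\end{equation}
where $\cM=im_1\La+m_2-m_3|y|^2/4$ and
$$m_1=\frac{\la_s}\la+b,\qquad m_2=\gamma_s-1,\qquad m_3=b_s+b^2-2bm_1 .$$
Let $w(t,x)=\la^{-1}e^{i\gamma-ib|y|^2/4}\e$ and $f=\e/\la$. Then
\begin{equation}\label{eqw}
iw_t+\Delta w+\cN=F,\qquad F(t,x)=\la^{-2}e^{i\gamma-ib|y|^2/4}G(s,y),
\end{equation}
where, for $t\ge0$,
\begin{equation}\label{defG}
\cN=|w|^2w,\qquad G=-Vf+\la^{-1}\big(\cM Q-2Q|\e|^2-Q\e^2\big).
\end{equation}
The outer scale and the small parameters are
$$\mu=\frac{\|\nabla Q\|_{L^2}}{\|\nabla w\|_{L^2}},\qquad h=\frac\la\mu,\qquad L=\log\frac1h,\qquad\eta=\frac hL .$$
The charge $q$ and the effective mass deficit $\delta$ are defined by
$$p=p[\e],\qquad\xi=\xi[\e],\qquad q=\frac{e^{i\gamma}p}\la,\qquad n=2(\e_1,Q),$$
\begin{equation}\label{defdelta}
\delta=-n-2\cG,\qquad\cG=|p|^2(B,B)+\Re(p^2)(A,B)+2\Re\big(p(B,\xi)\big).
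\end{equation}
Note that $M(u)=M(Q)+n+M(w)$.

\subsection{The initial data}

The constants are chosen in the following order: a universal $\tau_0>0$ (in Lemma \ref{energy}), a large $L_*$, a small $\alpha$, a small $\la_0$, and last the size of $\mathcal O$. Implicit constants depend on none of the last four.

Let $Z$ be the positive multiple of $Q$ with $M(Z)=M(Q)+\alpha/2$. Then $E(Z)\le-c\alpha$. Let $L_0=|\log\la_0|$ and $q_0=Z(0)/L_0$. Our estimates involve the recent past, so we provide the data with an artificial past. For $-1\le t\le0$ let
$$w^\flat(t,x)=\frac{Z(x)}{L_0}A\Big(\frac x{\la_0}\Big)+q_0e^{2it/\la_0^2}B\Big(\frac x{\la_0}\Big)+\frac{e^{it/\la_0^2}}{\la_0}d\Big(\frac x{\la_0}\Big),$$
and let $u_0^\flat=\la_0^{-1}Q(\cdot/\la_0)+w^\flat(0)$. The parameters are $(\la,\gamma,b)=(\la_0,s,0)$. Here $d$ is the real combination of $\La Q$ and $\rho$ for which, at $t=0$,
$$(\e_1,|y|^2Q)=0,\qquad n=-\big(\pi+2(B,B)+2(A,B)\big)\la_0^2q_0^2 .$$
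Since $\Pi(A+B)=0$ and $Z(\la_0y)=Z(0)+O(\la_0^2|y|^2)$, we have $d=O(\la_0^2/L_0^2)$. As $u_0^\flat$ is real, \eqref{ortho} holds. Moreover $q=q_0(1+O(\la_0))$ and $\delta(0)=\pi\la_0^2q_0^2(1+O(\la_0))$.

By \eqref{AB}, $w^\flat$ solves \eqref{eqw} with
$$\cN=-\frac1{L_0}\Big[A\Big(\frac x{\la_0}\Big)\Delta Z+2\nabla Z\cdot\nabla\Big(A\Big(\frac x{\la_0}\Big)\Big)\Big],$$
$$G=\frac{Z(\la_0y)}{L_0}e^{-is}\Delta A+q_0e^{is}(\Delta-2)B+\frac{(\Delta-1)d}{\la_0} .$$
From $|\nabla^j(A(x/\la_0))|\lesssim(|x|+\la_0)^{-j}$ for $j\ge1$, and $|\nabla Z|\lesssim|x|$, we get $|\nabla\cN|\lesssim|x|^{-1}e^{-|x|/2}$ and $\|w^\flat-Z\|_{H^1}^2\lesssim1/L_0$. As $\la_0\to0$, we have $M(u_0^\flat)\to2M(Q)+\alpha/2$, and $E(u_0^\flat)\to E(Z)$ by \eqref{Ediff} below.

Let $\mathcal O$ be a small ball around $u_0^\flat$ in $H^2_{rad}$. For $u_0\in\mathcal O$, we define the parameters and $w(0)$ by \eqref{decomp}, \eqref{ortho}. For $-1\le t<0$ we set
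$$w(t)=w^\flat(t)+e^{it\Delta}\big(w(0)-w^\flat(0)\big).$$
On this interval we keep $\la$, $b$, $\delta$ equal to their values at $t=0$, and $\gamma_s=1$. We keep $\cN$ and $F$ as for $w^\flat$, so that \eqref{eqw} holds and defines $G$. The quantities $\e,f,\mu,p,q,\xi$ are defined from $w$ as before. The following bounds hold on $[-1,0]$ for $u_0^\flat$, and so for $u_0\in\mathcal O$ by continuity:
\begin{equation}\label{past}
\begin{gathered}
\|w-Q\|_{H^1}\lesssim\alpha,\qquad\|\cN\|_Y+\|w\|_{H^2(|x|\ge1)}+\|u_0\|_{H^2(|x|\ge1)}\lesssim1,\\
\la\|G+Vf\|_++\|\Pi\e\|_++\|\xi\|_-+|p_s+ip|+|b|\lesssim\eta^2 .
\end{gathered}
\end{equation}

Let $\Phi'(r)=2r\chi_0(r)$, $\Phi(0)=0$, where $\chi_0$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $I_R(t)=\int R^2\Phi(|x|/R)|u|^2$. Since $u_0^\flat$ is real and $\|xu_0^\flat\|_{L^2}\lesssim1$, we may also assume that on $\mathcal O$ the mass is as in the theorem and
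\begin{equation}\label{data}
E(u_0)\le-c\alpha,\qquad I_R(0)\lesssim1\ \text{ and }\ |I_R'(0)|\le\alpha\ \text{ for }R\le1/\alpha .
\end{equation}

\subsection{The bootstrap}

Let $\theta=1/50$ and $\kappa=1/100$. We assume that the decomposition exists on $[0,t^*]$, $t^*<T$, and that for all $t\in[-1,t^*]$:
\begin{gather}
L\ge L_*,\qquad\tfrac12Q(0)\le\mu L|q|\le2Q(0),\qquad\|\xi\|_-\le\eta,\label{H1}\\
\Big|\frac{\delta}{\pi|p|^2}-1\Big|+\frac{|b|}h\le h^\theta,\label{H2}\\
\Big|\frac{q(t')}{q(t)}-1\Big|+\Big|\log\frac{\la(t')}{\la(t)}\Big|\le\sqrt L\Big(\frac{t-t'}{\mu^2}+h^2\Big)^\theta .\label{H3}
\end{gather}
In \eqref{H3}, $\mu,h,L$ are taken at time $t$, and $\max(-1,t-\tau_0\mu^2)\le t'\le t$. These inequalities hold strictly for $t\le0$.

\begin{proposition}[Bootstrap]\label{boot}
The inequalities \eqref{H1}--\eqref{H3} hold strictly on $[0,t^*]$. Hence they hold on $[0,T)$.
\end{proposition}

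We assume \eqref{H1}--\eqref{H3} until the end of section \ref{subdamp}. We first collect some direct consequences for $t\ge0$. We have $|p|\sim\eta$, $\delta\sim\eta^2$, $|n|\lesssim\eta^2$, $\|\e\|_-\lesssim\eta$ and $\|\nabla\e\|_-\lesssim h$. By the Gagliardo--Nirenberg inequality,
$$\|e^{-|y|/4}\e\|_{L^4}^2\lesssim\eta h,\qquad\|e^{-|y|/4}\e\|_{L^3}^3\lesssim\eta^2h .$$
We differentiate \eqref{ortho} using \eqref{eqe}. With $m=(m_1,m_2,m_3)$,
\begin{equation}\label{mod}
\begin{aligned}
4\sigma m_1&=-(\Im\e^2,|y|^2Q^2)+O(\eta^2h+\eta|m|),\\
\sigma m_3&=n+(2|\e|^2+\Re\e^2,Q\La Q)+O(\eta^2h+\eta|m|),\\
2\sigma m_2&=\tfrac14m_3(|y|^2Q,\rho)+(2|\e|^2+\Re\e^2,Q\rho)+O(\eta^2h+\eta|m|).
\end{aligned}
\end{equation}
Since $\cL(pA+\bar pB)=-ipA+i\bar pB$, we conclude from \eqref{mod}, \eqref{eqe} and \eqref{defG} that
\begin{equation}\label{basic}
|m|+\|\Pi\e\|_+\lesssim\eta^2,\qquad|p_s+ip|\lesssim\|\xi\|_-+\eta^2,\qquad\|G+Vf\|_+\lesssim\frac\eta\mu,\qquad\|G\|_+\lesssim\frac1{\mu L} .
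\end{equation}
By \eqref{past}, these bounds also hold for $t<0$.

\subsection{Virial and energy estimates}

\begin{lemma}[Localized virial]\label{virial}
We have $T\lesssim\alpha^{-1/2}$, and $I_{1/\alpha}\lesssim1$ on $[0,T)$. For $0<\tau\le t_0<T$,
\begin{equation}\label{exterior}
\int_{\max(0,t_0-2\tau)}^{t_0-\tau}\int_{|x|\ge2\sqrt\tau}|\nabla u|^2\,dx\,dt\lesssim1 .
\end{equation}
\end{lemma}

\pf{Lemma \ref{virial}}
Take first $R=1$, and let $\psi=4-\Delta\Phi$. Then
$$I_1''=16E(u_0)-4\int(2-\Phi'')|\nabla u|^2+\int\psi|u|^4-\int\Delta^2\Phi\,|u|^2 .$$
We have $0\le\psi\le2(2-\Phi'')$, and $\psi=0$ for $r\le1$. Integrating $(\psi|u|^2)'$ gives $\psi|u|^2\lesssim\|\psi\nabla u\|_{L^2}+1$. Hence $\int\psi|u|^4\le2\int(2-\Phi'')|\nabla u|^2+C$. By scaling, for all $R$,
\begin{equation}\label{IR}
I_R''\le16E(u_0)-4\int_{|x|\ge2R}|\nabla u|^2+\frac C{R^2} .
\end{equation}
With $R=1/\alpha$ and \eqref{data}, $0\le I_R(t)\le C+\alpha t-c\alpha t^2$. This proves the first two claims.

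Now let $R=\sqrt\tau$, so that $R\le1/\alpha$, $0\le I_R\lesssim\tau$ and $I_R''\le C/\tau$. Taylor's formula between $t_0-\tau$ and $t_0$ gives $I_R'(t_0-\tau)\ge-C$. We also have $I_R'(t)\le C$ for every $t$: for $t\ge\tau$ by Taylor's formula between $t$ and $t-\tau$, and for $t\le\tau$ by \eqref{data}. Integrating \eqref{IR} gives \eqref{exterior}. \qed

\begin{lemma}[Energy trapping]\label{energy}
On $[-1,t^*]$ there is a phase $\vartheta(t)$ such that
\begin{equation}\label{trap}
\frac1L+\|\mu w(\mu\cdot)-e^{i\vartheta}Q\|_{H^1}^2\lesssim\alpha .
\end{equation}
Moreover, there is a universal $\tau_0>0$ such that $\tau_0\mu^2\le1$ and
\begin{equation}\label{mucomp}
\tfrac12\le\mu(t')/\mu(t)\le2\qquad\text{for }|t-t'|\le\tau_0\mu(t)^2 .
\end{equation}
\end{lemma}

The proof does not use \eqref{H3}. For $\alpha$ small, \eqref{trap} improves the bound $L\ge L_*$.

\pf{Lemma \ref{energy}}
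\step{1}{A variational bound.}
Let $v\in H^1$ with $\|\nabla v\|_{L^2}=\|\nabla Q\|_{L^2}$, and assume that $D(v)=(M(v)-M(Q))_++E(v)_+$ is small. Then
\begin{equation}\label{var}
\inf_\vartheta\|v-e^{i\vartheta}Q\|_{H^1}^2\lesssim D(v).
\end{equation}
Indeed, by the variational characterization of $Q$ (see \cite{MR1}), we can write $\nu v(\nu\cdot)=e^{i\vartheta}(Q+g)$, with $g$ and $\nu-1$ small and $(g_1,|y|^2Q)=(g_2,\rho)=0$. Let $d=M(v)-M(Q)=2(g_1,Q)+M(g)$. By \eqref{coer},
$$2\nu^2E(v)+d=(L_+g_1,g_1)+(L_-g_2,g_2)+O(\|g\|_{H^1}^3)\ge c\|g\|_{H^1}^2-Cd^2 .$$
Since $d$ is small and $|\nu-1|\lesssim\|g\|_{H^1}$, this gives \eqref{var}.

\step{2}{Proof of \eqref{trap}.}
By \eqref{past} we may take $t\ge0$. We expand the energy using \eqref{ortho}:
\begin{equation}\label{Ediff}
\la^2\big(E(u)-E(w)\big)=\frac{\sigma b^2}2-\frac n2+O\Big(\int Q^2|\e|^2+Q|\e|^3\Big)=O(\eta^2).
\end{equation}
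Thus $\mu^2E(w)\le CL^{-2}$, and $v=\mu w(\mu\cdot)$ satisfies $D(v)\lesssim\alpha+L^{-2}$.

On the other hand, $v$ is small at the scale $h$, because $(v(h\cdot),e^{ib|y|^2/4}\varphi)=\mu q=O(1/L)$. The same pairing with $Q(h\cdot)$ is close to $Q(0)$. The logarithmic radial bound gives
\begin{equation}\label{hole}
\frac1L\lesssim\inf_\vartheta\|v-e^{i\vartheta}Q\|_{H^1}^2\lesssim D(v).
\end{equation}
The term $L^{-2}$ is absorbed since $L\ge L_*$, and \eqref{trap} follows.

\step{3}{Control of $\mu$.}
By \eqref{trap}, $u$ has mass $\gtrsim1$ in $|x|\ge\mu$. So $\min(\mu,1/\alpha)^2\lesssim I_{1/\alpha}\lesssim1$, and $\mu\lesssim1$.

Now rescale so that $\mu(t)=1$. As long as $\mu(t')\in[\frac12,2]$, \eqref{eqw} and \eqref{basic} give $|\pa_{t'}(w,Q)|\lesssim1$. Hence $|(w(t'),Q)|\ge M(Q)-C\sqrt\alpha-C|t-t'|$. If $\mu(t')\in\{\frac12,2\}$, then \eqref{trap} gives $|(w(t'),Q)|\le(2Q(2\cdot),Q)+C\sqrt\alpha$. Since $(2Q(2\cdot),Q)<M(Q)$, this forces $|t-t'|\gtrsim1$. \qed

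\medskip
\noindent{\bf Conventions for the rest of the bootstrap.} We fix $t_0\in[0,t^*]$ and rescale so that $\mu(t_0)=1$. The letters $h,L,\eta$ without argument refer to $t_0$, so that $\la(t_0)=h$. Let
$$t_1=t_0-\tau_0,\qquad J=[t_0-\tau_0/2,t_0],\qquad s_j=s(t_j),\qquad\beta=h^{1+\kappa}.$$
If $t_1<0$, the scaling factor is of size one by \eqref{mucomp}, and \eqref{past} is preserved. We write $h^{o(1)}$ for a factor $e^{O(\sqrt L)}$. By \eqref{H1}--\eqref{H3}, \eqref{basic}, \eqref{mucomp} and \eqref{Ybound}, on $[t_1,t_0]$,
\begin{equation}\label{window}
\begin{gathered}
\la=h^{1+o(1)},\qquad|q|\sim\frac1L,\qquad\|G\|_+\lesssim\frac1L,\qquad\|\cN\|_Y\lesssim1,\\
\Big|\frac{\la_s}\la\Big|+|b|+|\gamma_s-1|\le\beta .
\end{gathered}
\end{equation}
Every estimate proved at $t_0$ holds, after rescaling, at all times of $[0,t^*]$.

\section{Regularity of the incoming field}\label{secin}

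We split off the part of $w$ recently emitted by the narrow bubble:
\begin{equation}\label{duhamel}
w(t)=z(t)-i\int_{t_1}^te^{i(t-t')\Delta}F\,dt',\qquad z(t)=e^{i(t-t_1)\Delta}w(t_1)+i\int_{t_1}^te^{i(t-t')\Delta}\cN\,dt' .
\end{equation}
Let $z_0(t)=z(t,0)$. The $H^1$ bound alone would only give the exponents $1/2$ and $1$ in \eqref{z1} below, in place of $3/4$ and $3/2$.

\begin{proposition}[Incoming field]\label{incoming}
There holds
\begin{equation}\label{z1}
\sup_{|x|\le1}\|z(\cdot,x)\|_{H^{3/4}(J)}\lesssim1,\qquad\|z(\cdot,x)-z_0\|_{L^2(J)}\lesssim|x|^{3/2}\ \text{ for all }x .
\end{equation}
Moreover,
\begin{equation}\label{z2}
\begin{gathered}
\|z_0\|_{\mathcal C^{1/4}(J)}\lesssim1,\qquad\|z(\cdot,x)-z_0\|_{L^\infty(J)}\lesssim|x|^{1/2}\ \text{ for }|x|\le1,\\
|z_0(t_0)|=Q(0)+O(\alpha^{1/10}).
\end{gathered}
\end{equation}
\end{proposition}

\pf{Proposition \ref{incoming}}
\step{1}{The Duhamel term.}
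Let $|k|\ge1$, $\Im k>0$, let $g$ vanish at infinity with $\|g\|_Y\le1$, and let $v=\mathsf R(k)g$. We claim that
\begin{equation}\label{resY}
\|v\|_{L^\infty}\lesssim|k|^{-3/2},\qquad|v(r)-v(0)|\lesssim r^{3/2}.
\end{equation}
We have $g=-\int_0^\infty g'(R)\mathbf 1_{r<R}\,dR$, and $\int|g'(R)|R^{1/2}dR\lesssim1$ by Cauchy--Schwarz. So the first bound follows from
$$|\mathsf R(k)\mathbf 1_{r<R}|\lesssim R^{1/2}|k|^{-3/2}.$$
For $|k|R\le1$ this follows from $|H_0^{(1)}(kr)|\lesssim1+|kr|^{-3/2}$. For $|k|R\ge1$ we use the formula
$$\mathsf R(k)\mathbf 1_{r<R}=\begin{cases}k^{-2}-\frac{i\pi R}{2k}H_1^{(1)}(kR)J_0(kr),&r\le R,\\[1mm]-\frac{i\pi R}{2k}J_1(kR)H_0^{(1)}(kr),&r\ge R,\end{cases}$$
and the bounds $|J_j(\zeta)|\lesssim e^{\Im\zeta}$, and $|H_j^{(1)}(\zeta)|\lesssim|\zeta|^{-1/2}e^{-\Im\zeta}$ for $|\zeta|\ge1$. Next, $|\Delta v|\le|k|^2|v|+|g|\lesssim|k|^{1/2}+r^{-1/2}$. Hence
$$|v(r)-v(0)|\lesssim\min\big(|k|^{-3/2},\,|k|^{1/2}r^2+r^{3/2}\big)\lesssim r^{3/2},$$
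and \eqref{resY} is proved.

Extend $\cN$ by zero outside $[t_1,t_0]$ and take the Laplace transform in $t-t_1$ on the line $\Re\zeta=1$, where $k^2=i\zeta$. Then \eqref{resY} and Plancherel's theorem give \eqref{z1} for the integral term of $z$.

\step{2}{The free term.}
Let $\mathsf m$ be a fixed real smooth function supported in $[\frac12,2]$, and $P_N=\mathsf m(|\nabla|/N)$. We claim that for $N$ larger than a universal constant,
\begin{equation}\label{free}
\sup_{|x|\le1}\big\|\big(P_Ne^{i(t-t_1)\Delta}w(t_1)\big)(x)\big\|_{L^2(J)}\lesssim N^{-2}.
\end{equation}
Assume this, and apply it also to $N^{-2}\Delta P_N$. Then the time derivative and the Laplacian of the same function are $O(1)$ in $L^2(J)$. So the frequency $N$ contributes $O(N^{-1/2})$ to the first norm in \eqref{z1}, and $O(\min(N^{-2},|x|^2))$ to the second. Summation over dyadic $N$ gives \eqref{z1} for $|x|\le1$, the low frequencies being harmless. For $|x|\ge1$ we use the radial $H^1$ bound.

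To prove \eqref{free}, let $\|g\|_{L^2(J)}=1$, let $\varsigma$ be the uniform probability measure on the circle of radius $|x|$, and let
$$W(t')=\int_Jg(t)\,e^{i(t'-t)\Delta}P_N\varsigma\,dt .$$
We must bound $(w(t_1),\overline{W(t_1)})$. The free wave $W$ has frequency $\sim N$. Plancherel's theorem in the square of the frequency gives $\|W\|_{L^2}\lesssim1$. For $t'\le t_1$ let $\tau=t_0-t'\ge\tau_0$, so that $t-t'\ge\tau/2$ for $t\in J$. By nonstationary phase,
\begin{equation}\label{nonstat}
|W(t')|+|\nabla W(t')|\lesssim(N^2\tau)^{-100}\qquad\text{for }r\le N\tau/8 .
\end{equation}
Let $\chi(t')=1-\chi_0(16r/(N\tau))$. By \eqref{nonstat} we may replace $w(t_1)$ by $\chi w(t_1)$. If $t_1\le0$, this function is bounded in $H^2$ by \eqref{past}, and \eqref{free} follows.

If $t_1>0$, we may further replace $\chi w(t_1)$ by $\chi u(t_1)$, by the decay of $Q$. From \eqref{nls} and \eqref{nonstat},
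$$\frac d{dt'}(\chi u,\overline W)=i(\chi|u|^2u,\overline W)+O\big((N^2\tau)^{-10}\big).$$
Let $\cE(t')=\int_{r\ge N\tau/16}|\nabla u|^2$. The exterior radial bound gives
$$|(\chi|u|^2u,\overline W)|\lesssim\frac1N\|\nabla(\chi|u|^2u)\|_{L^2}\lesssim\frac{\cE(t')+(N\tau)^{-2}}{N^2\tau} .$$
Since $N\tau/16\ge2\sqrt\tau$, \eqref{exterior} bounds the integral of $\cE$ over each dyadic range of $\tau$ by a constant. The integral over $0\le t'\le t_1$ is therefore $O(N^{-2})$.

It remains to bound the term at $t'=0$. In the present units, $\mu(0)\gtrsim1$ by the upper bound on $\mu$ in Lemma \ref{energy}. Also $\mu(0)^2\lesssim t_0$: either $t_0\ge\tau_0\mu(0)^2$, or $\mu(0)\le2$ by \eqref{mucomp}, while $t_0\ge\tau_0$. So $\chi(0)$ is supported in $r\ge\mu(0)$, and $\|\chi u_0\|_{H^2}\lesssim1$ by \eqref{past}. This term is $O(N^{-2})$ as well, and \eqref{free} is proved.

\step{3}{Pointwise bounds.}
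The first two bounds in \eqref{z2} follow from \eqref{z1}, by Sobolev embedding and the inequality $\|g\|_{L^\infty}\lesssim\|g\|_{L^2}^{1/3}\|g\|_{H^{3/4}}^{2/3}$. For the last one, test \eqref{duhamel} at $t_0$ against a mollifier of width $\nu\le1$. Since $\|F\|_{L^1}\lesssim1/L$, \eqref{trap} gives
$$|z_0(t_0)|=Q(0)+O\big(\nu^{1/2}+\nu^{-2}\sqrt\alpha\big).$$
We take $\nu=\alpha^{1/5}$. \qed

\section{Dynamics of the narrow bubble}\label{secinner}

\subsection{Slaving of the radiation}

In this subsection and in Lemma \ref{charge}, a prime on $t,\la,\gamma,b,q$ denotes the value at $s'$. In renormalized variables, \eqref{duhamel} reads
\begin{equation}\label{BS}
f(s)=e^{-i\gamma+ib|y|^2/4}z(t,\la y)+\int_{s_1}^sK(s,s')G(s')\,ds' .
\end{equation}
The operator $K(s,s')$ has norm $\la'/\la$ on $L^2$, and its kernel is $-\frac1{4\pi}ae^{i\Theta}$, with
$$a=\frac{e^{-i(\gamma-\gamma')}\la'^2}{t-t'},\qquad\Theta=\frac{|\la y-\la'y'|^2}{4(t-t')}+\frac{b|y|^2-b'|y'|^2}4 .$$
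Let $\tau=s-s'$ and $\varpi=\langle y\rangle^2+\langle y'\rangle^2$. The kernel of $K_0(\tau)$ has the same form, with $a_0=e^{-i\tau}/\tau$ and $\Theta_0=|y-y'|^2/(4\tau)$.

For $\tau\le2/\beta$, \eqref{window} gives $\la'/\la=1+O(\beta\tau)$, $t-t'=\la^2\tau(1+O(\beta\tau))$, $t-t'\sim\la^2\tau$ and $\gamma-\gamma'=\tau+O(\beta\tau)$. Hence
\begin{equation}\label{near}
|a-a_0|\lesssim\beta,\qquad\big|\pa_s\big(e^{is}(a-a_0)\big)\big|\lesssim\frac\beta\tau,\qquad|\Theta-\Theta_0|\lesssim\beta\varpi .
\end{equation}
For the distant past we use $|a|\,ds'=dt'/(t-t')$. For $1\le S\le2/\beta$,
\begin{equation}\label{far}
\begin{aligned}
\int_{s_1}^{s-S}\Big(\sup_{y,y'}\frac{|a\Theta|}\varpi+|\pa_s(e^{is}a)|\Big)ds'&\lesssim\int_{c\la^2S\le t-t'\le\tau_0}\Big(\frac{h^{2+o(1)}}{(t-t')^2}+\frac\beta{t-t'}\Big)dt'\\
&\lesssim\frac{h^{o(1)}}S .
\end{aligned}
\end{equation}
A kernel bounded by $\varpi$ defines a bounded operator from $X_+$ to $X_-$.

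\begin{proposition}[Slaving]\label{slaving}
There holds
\begin{equation}\label{avg}
\int_{s_0-1/\beta}^{s_0}\|\xi\|_-^2\,ds\lesssim\eta^2h^{1-\kappa},
\end{equation}
and, at time $t_0$,
\begin{equation}\label{point}
\|\xi\|_-+|p_s+ip|\lesssim h^{6/5},\qquad|q_s|\lesssim h^{1/5}.
\end{equation}
\end{proposition}

This improves the bound $\|\xi\|_-\le\eta$. For negative times, \eqref{point} follows from \eqref{past}.

\pf{Proposition \ref{slaving}}
\step{1}{Reduction to Proposition \ref{linear}.}
Let $s_-=s_0-2/\beta$. On $[s_--1,s_0]$ we have $\la\sim h$ and $t\in J$. Let $\psi(s)$ be a cut off equal to $0$ for $s\le s_-$ and to $1$ for $s\ge s_0-1/\beta$, with $|\psi_s|\lesssim\beta$. Let $\tilde z_0(s)$ be the convolution in $s$ of $z_0$ with a smooth probability density supported in $[0,1]$. Define
$$\mathsf k(s,s')=e^{is}\big(\psi(s)a-\psi(s')a_0\big),$$
$$c(s)=\psi(s)e^{i(s-\gamma)}\tilde z_0(s)-\frac1{4\pi}\int_{s_1}^s\big(1-\chi_0(\tau)\big)\mathsf k(s,s')(G(s'),1)\,ds' .$$
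Then $c(s_-)=0$. Define $g$ by $\psi f=e^{-is}c+g+K_0*(\psi G)$. We claim that
\begin{equation}\label{cg}
\int_{s_-}^{s_0}\big(|c'|^2+\|g\|_-^2\big)ds\lesssim h .
\end{equation}

Consider first the terms containing $G$. For $\tau\le2/\beta$, \eqref{near} gives $|\mathsf k|\lesssim\beta$ and $|\pa_s\mathsf k|\lesssim\beta/\tau$. For $\tau\ge2/\beta$ we have $\psi(s')=0$ and use \eqref{far}. So these terms contribute $O(\beta h^{o(1)})$ to $c'$. By \eqref{BS}, they contribute to $g$ through the kernel
$$\psi(s)ae^{i\Theta}-\psi(s')a_0e^{i\Theta_0}-\big(1-\chi_0(\tau)\big)e^{-is}\mathsf k .$$
For $\beta\le\tau\le2/\beta$, this kernel is $O(\beta\varpi/\tau)$ by \eqref{near}. For $\tau\le\beta$ we use the $L^2$ bounds on $K$ and $K_0$, and for $\tau\ge2/\beta$ we use \eqref{far}. The result is again $O(\beta h^{o(1)})$. The contribution to \eqref{cg} is $\beta h^{o(1)}\le h$.

Consider now the terms containing $z$. Those in which $b$, $\gamma_s-1$ or $\psi_s$ multiplies $z_0$ or $\tilde z_0$ are $O(\beta)$. By \eqref{z1} and $\la\sim h$, the others are controlled by
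$$\int_{s_-}^{s_0}\|z(t,\la\cdot)-z_0\|_-^2\,ds\lesssim h^{-4}\int e^{-c|x|/h}|x|^3dx\lesssim h$$
and
$$\int_{s_-}^{s_0}\big(|z_0-\tilde z_0|^2+|\pa_s\tilde z_0|^2\big)ds\lesssim h^{-4}\iint_{t,t'\in J,\ |t-t'|\lesssim h^2}|z_0(t)-z_0(t')|^2dt\,dt'\lesssim h .$$
This proves \eqref{cg}. We apply Proposition \ref{linear} to $\psi f$ and use \eqref{basic}:
$$\int_{s_0-1/\beta}^{s_0}\|\xi[f]\|_-^2\,ds\lesssim h+\frac{\eta^2}\beta\lesssim\frac{\eta^2}\beta .$$
Since $\xi=\la\,\xi[f]$, this is \eqref{avg}.

\step{2}{Pointwise bounds.}
For $s>0$, \eqref{eqe} and an integration by parts give $|\frac d{ds}\|\xi\|_-^2|\lesssim h^2$, because $\|\nabla\e\|_-+\|\nabla\xi\|_-\lesssim h$ and $\|\e\|_{L^6}^3\lesssim h^2$. Let $\nu=\|\xi(s_0)\|_-^2\le\eta^2$. Then $\|\xi\|_-^2\ge\nu/2$ for $\max(0,s_0-c\nu/h^2)\le s\le s_0$. If this interval reaches $s=0$, then $\nu\lesssim\eta^4$ by \eqref{past}. Otherwise \eqref{avg} gives $\nu^2\lesssim h^{5-\kappa}$. In both cases $\|\xi\|_-\lesssim h^{6/5}$. The other bounds follow from \eqref{basic} and
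$$q_s=\frac{e^{i\gamma}}\la\Big(p_s+ip+im_2p-\frac{\la_s}\la p\Big).\qed$$

\subsection{Mass deficit and reduced equation}

\begin{lemma}\label{normal}
For $t\in[t_1,t_0]$,
\begin{equation}\label{deltalaw}
\Big|\log\frac{\delta(t)}{\delta(t_0)}\Big|\lesssim t_0-t+h^{1-2\kappa}.
\end{equation}
Moreover, there is a continuous, piecewise $\mathcal C^1$ function $\tilde b=b+O(\eta^2)$ such that, at each time,
\begin{equation}\label{reduced}
\frac{\la_s}\la=-\tilde b+O(\eta^2),\qquad\sigma\tilde b_s=\pi|p|^2-\delta+O(h^{2+2\theta}).
\end{equation}
\end{lemma}

\pf{Lemma \ref{normal}}
For negative times $\delta$ is constant and we take $\tilde b$ constant, so we only consider $t\ge0$. Let $\e_0=pA+\bar pB$ and $\dot p=p_s+ip$.

\step{1}{Cancellation of the quadratic terms.}
By \eqref{eqe} and \eqref{AB},
$$n_s=-2\Im(\cR,Q),\qquad(B,\e)_s=i(B,\e)-i(Q^2,A\e-B\bar\e)+i(B,\cR).$$
We rewrite \eqref{defdelta} as $\cG=2\Re(p(B,\e))-|p|^2(B,B)-\Re(p^2)(A,B)$ and differentiate:
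$$\cG_s=2\Re\big(\dot p(B,\xi)\big)+2\Im(Q^2,\e_0\e)-2\Im(p^2)(A,B)-2\Im\big(p(B,\cR)\big).$$
By the first identity in \eqref{poho}, $2\Im(p^2)(A,B)=\Im(Q^2,\e_0^2)$. Since $2\e_0\e-\e_0^2=\e^2-\xi^2$, the term $\Im(Q^2,\e^2)$ cancels in $\delta_s$:
$$\delta_s=2\Im(Q^2,\xi^2)-4\Re\big(\dot p(B,\xi)\big)+2\Im(|\e|^2\e-\cM\e,Q)+4\Im\big(p(B,\cR)\big).$$

\step{2}{The cubic terms oscillate.}
By \eqref{mod} and \eqref{defdelta}, each $m_j$ is a multiple of $\delta$, plus a quadratic form in $(p,\bar p)$, plus $O(\eta\|\xi\|_-+\eta^2h)$. We replace $\e$ by $\e_0$ in the last two terms of $\delta_s$, using $\|e^{-|y|/4}\xi\|_{L^3}^3\lesssim h\|\xi\|_-^2$. With \eqref{basic}, we obtain
$$\delta_s=\Re\big(\nu_1p^3+\nu_2|p|^2p+\nu_3\delta p\big)+O\big(\|\xi\|_-^2+\eta^2h^2\big)$$
for some constants $\nu_j\in\CC$. Let $P=\Re(\frac i3\nu_1p^3+i\nu_2|p|^2p+i\nu_3\delta p)=O(\eta^3)$. Since $p_s=-ip+\dot p$,
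$$|(\delta-P)_s|\lesssim\|\xi\|_-^2+\eta^2h^2 .$$
By \eqref{avg}, $\delta$ varies by $O(\eta^2h^{1-\kappa})$ on $[s_0-1/\beta,s_0]$. So $\log\delta$ varies by $O(h^{1-\kappa})$, which is comparable to the length of this interval in the variable $t$. We cover $[t,t_0]$ from right to left by such intervals, each with its own value of $h$. The last one may be incomplete, and costs at most $h^{1-\kappa+o(1)}$. This gives \eqref{deltalaw}.

\step{3}{The force.}
We insert $\e=\e_0+\xi$ and $n=-\delta-2\cG$ into the second line of \eqref{mod}. The coefficient of $|p|^2$ is $2(Q\La Q,A^2+AB+B^2)-2(B,B)$, which equals $\pi$ by \eqref{poho}. With \eqref{point} and \eqref{H2}, we get for some $c_1\in\RR$
$$\sigma b_s=\pi|p|^2-\delta+c_1\Re(p^2)+O(h^{2+2\theta}).$$
Since $(\Im p^2)_s=-2\Re(p^2)+O(h^{11/5})$, the function $\tilde b=b+\frac{c_1}{2\sigma}\Im(p^2)$ satisfies \eqref{reduced}. \qed

\section{Damping and proof of Theorem \ref{main}}\label{secdamp}

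\subsection{The equation for the charge}

Let $\tau_*=h^{2-1/20}$ and $k(t)=\frac1{2(t+\tau_*)}$.

\begin{lemma}\label{charge}
There is a universal $c_0\in\CC$ such that, for $t\in J$,
\begin{equation}\label{volterra}
q(t)\Big(c_0+\frac12\log\frac{\tau_*}{\la(t)^2}\Big)+\int_{t_1}^tk(t-t')q(t')\,dt'=z_0(t)+O(h^{1/21}).
\end{equation}
\end{lemma}

\pf{Lemma \ref{charge}}
We pair \eqref{BS} with $e^{i\gamma}\varphi$. The left side gives $q$. The term in $z$ gives $z_0+O(h^{1/3})$, by \eqref{z2}. By \eqref{basic}, \eqref{point} and \eqref{AB}, on $[t_1,t_0]$,
$$G=e^{-i\gamma}q\,\Delta A+e^{i\gamma}\bar q\,(\Delta-2)B+O_{X_+}(h^{1/5+o(1)}),\qquad|q_s|\le h^{1/5+o(1)} .$$
We split the integral at $s-s'=S:=\tau_*/\la(t)^2=h^{-1/20+o(1)}$. All the errors below are at most $h^{o(1)}(S^{-1}+h^{1/5}S)\le h^{1/21}$.

For $s-s'\le S$, we replace $K$ by $K_0$ using \eqref{near}, $q'$ by $q$, and $\gamma'$ by $\gamma-(s-s')$. This gives
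$$-iq\int_0^S(e^{i\tau\Delta}\Delta A,\varphi)\,d\tau+e^{2i\gamma}\bar q\,\big(B-e^{iS(\Delta-2)}B,\varphi\big).$$
The second term is $O(1/S)$, since $(B,\varphi)=0$. As $\int\Delta A=2\pi$, we have $-i(e^{i\tau\Delta}\Delta A,\varphi)=-\frac1{2\tau}+O(\tau^{-2})$ for $\tau\ge1$. So the first term is $q(1-c_0-\frac12\log S)+O(1/S)$, which defines $c_0$.

For $s-s'\ge S$, we replace $e^{i\Theta}$ by $1$ using \eqref{far}. This gives
$$-\frac1{4\pi}\int_{s_1}^{s-S}\big(2\pi q'-2(B,1)e^{2i\gamma'}\bar q'\big)\frac{\la'^2}{t-t'}\,ds' .$$
The oscillating part is an error term, after one integration by parts in $s'$. At $s'=s-S$ we have $t-t'=\tau_*(1+O(\beta S))$. So the other part is $-\frac12\int_{t_1}^{t-\tau_*}q'\frac{dt'}{t-t'}$, up to an error term.

Finally, the function $k(t)-\frac1{2t}\mathbf 1_{t>\tau_*}$ has integral zero on $(0,\infty)$ and is $O(\tau_*(t+\tau_*)^{-2})$. By the bound on $q_s$, we may replace the sharply cut kernel by $k$. \qed

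\begin{lemma}\label{holder}
We have $L|q(t_0)|=Q(0)+O(\alpha^{1/10})$. For $0\le\tau\le\tau_0$,
\begin{equation}\label{hold}
\Big|\frac{q(t_0-\tau)}{q(t_0)}-1\Big|+\Big|\log\frac{\la(t_0-\tau)}{\la(t_0)}\Big|\lesssim(\tau+h^2)^\theta .
\end{equation}
\end{lemma}

This improves \eqref{H3} and the remaining part of \eqref{H1}.

\pf{Lemma \ref{holder}}
By \eqref{H3}, \eqref{mucomp} and \eqref{window}, for all $t,t'\in[t_1,t_0]$,
\begin{equation}\label{weak}
|q(t)-q(t')|\lesssim L^{-1/2}(|t-t'|+\tau_*)^\theta .
\end{equation}
Thus \eqref{volterra} at $t_0$ reads $Lq(t_0)=z_0(t_0)+O(L^{-1/2})$. The first claim follows from \eqref{z2} and \eqref{trap}.

Let $\Delta_q$ and $\Delta_\la$ be the two terms on the left of \eqref{hold}. We claim that
\begin{equation}\label{Dla}
\Delta_\la\lesssim\Delta_q+\tau^\theta .
\end{equation}
If $\tau\le h$, then \eqref{H2} and \eqref{basic} give $\Delta_\la\lesssim h^{\theta-1}\tau\le\tau^\theta$. If $\tau\ge h$, then $h(t_0-\tau)\lesssim\tau$. Indeed, by \eqref{H3} this quantity is $O(h)$ for $\tau\le\sqrt h$, and it is always at most $\sqrt h$. So \eqref{H2} gives $\pi\la^2|q|^2=\delta(1+O(\tau^\theta))$ at both times, and \eqref{Dla} follows from \eqref{deltalaw}.

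It remains to bound $\Delta_q$. For $\tau\ge\tau_0/4$ we use $|q|\sim1/L$. For $\tau\le\tau_*$, \eqref{point} gives $\Delta_q\lesssim Lh^{3/20}\le h^{2\theta}$. Let now $\tau_*\le\tau\le\tau_0/4$. By \eqref{weak}, for $t\in[t_0-\tau,t_0]$,
$$\int_{t_1}^tk(t-t')q(t')\,dt'=\frac{q(t)}2\log\frac{\tau+\tau_*}{\tau_*}+\mathcal A(t)+O(\tau^\theta),$$
where $\mathcal A(t)=\int_{t_1}^{t-\tau}k(t-t')q(t')\,dt'$. Moreover,
$$\mathcal A'(t)=k(t-t_1)q(t-\tau)+\int_{t_1}^{t-\tau}k'(t-t')\big(q(t')-q(t-\tau)\big)dt'=O(\tau^{\theta-1}).$$
We subtract \eqref{volterra} at $t_0$ and at $t_0-\tau$, and use \eqref{z2} and $h^{1/21}\le\tau^\theta$:
$$\Big|c_0+\frac12\log\frac{\tau+\tau_*}{h^2}\Big|\,|q(t_0)-q(t_0-\tau)|\lesssim\tau^\theta+\frac{\Delta_\la}L .$$
The first factor is at least $L/50$. Hence $\Delta_q\lesssim\tau^\theta+\Delta_\la/L$, and \eqref{Dla} concludes the proof. \qed

\subsection{Damping of the oscillations}\label{subdamp}

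\begin{lemma}\label{damping}
At time $t_0$, the left side of \eqref{H2} is $O(L^Ch^{\theta+\theta\kappa/2})$.
\end{lemma}

This improves \eqref{H2}, and so completes the proof of Proposition \ref{boot}.

\pf{Lemma \ref{damping}}
\step{1}{Linearization.}
Let $\tau_w=h^{1-\kappa}$ and $\omega=\tau_w^\theta$. The frequency of the oscillations is $\Omega$, where
$$\Omega^2=\frac{2\pi|q(t_0)|^2}{\sigma h^2},\qquad\Omega\sim\frac1{hL},\qquad\frac1{\Omega\tau_w}\sim Lh^\kappa .$$
We write $\varrho$ for any quantity which is $O(L^C\omega h^\kappa)$. By our choice of $\theta$ and $\kappa$, this covers $\omega^2$, $h^{2\theta}$, $h^{1/21}$ and $\tau_w^{1/4}$. Let $D=\frac{\delta}{\pi|p|^2}(t_0)-1$, and
$$U_1=\log\frac\la h-\frac D2,\qquad U_2=-\frac{\tilde b}{\Omega h^2},\qquad U_3=\frac q{q(t_0)}-1,\qquad U=U_1+\Re U_3 .$$
Since $U(t_0)=-D/2$, it is enough to bound $U(t_0)$ and $U_2(t_0)$.

On $[t_2,t_0]$, $t_2=t_0-3\tau_w$, we have $|U_1|+|U_3|\lesssim\omega$ by \eqref{hold}, and $|U_2|\lesssim Lh^\theta$. By \eqref{deltalaw}, $\pi|p|^2-\delta=2\pi|p(t_0)|^2(U+\varrho)$. So \eqref{reduced} becomes
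$$\pa_tU_1=\Omega(U_2+\varrho),\qquad\pa_tU_2=-\Omega(U+\varrho).$$
Let $\ell_0=c_0+L/40$. We divide \eqref{volterra} by $q(t_0)$ and use \eqref{z2}. For $t\ge t_0-2\tau_w$,
$$\ell_0U_3-U_1+\int_{t_2}^tk(t-t')U_3(t')\,dt'=\Psi+\varrho,$$
$$\Psi(t)=\frac{z_0(t_0)}{q(t_0)}-\ell_0+\frac D2-\int_{t_1}^tk(t-t')\,dt'-\int_{t_1}^{t_2}k(t-t')U_3(t')\,dt' .$$
The equation itself gives $|\Psi|\lesssim L\omega$, and \eqref{hold} gives $|\Psi'|\lesssim\omega/\tau_w$.

\step{2}{Localization in time.}
Let $\psi(t)$ vanish for $t\le t_0-2\tau_w$ and equal $1$ for $t\ge t_0-\tau_w$, with $|\psi'|\lesssim1/\tau_w$. Let $\tilde U_j=\psi U_j$, $\tilde U=\psi U$, and
$$\tilde\Psi(t)=\psi(t)\Psi(t)+\int_{t_2}^tk(t-t')\big(\psi(t')-\psi(t)\big)U_3(t')\,dt' .$$
Then $|\tilde\Psi'|\lesssim L\omega/\tau_w$. All these functions vanish at $t_0-2\tau_w$, and
\begin{equation}\label{system}
\begin{gathered}
\pa_t\tilde U_1=\Omega(\tilde U_2+\varrho),\qquad\pa_t\tilde U_2=-\Omega(\tilde U+\varrho),\\
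\ell_0\tilde U_3+k*\tilde U_3=\tilde U_1+\tilde\Psi+\varrho,\qquad\pa_t\tilde\Psi=\Omega\varrho .
\end{gathered}
\end{equation}

\step{3}{The symbol.}
Extend the four terms $\varrho$ by zero after $t_0$, and extend the solution of the linear system \eqref{system} accordingly. Take the Laplace transform in $t-t_0+2\tau_w$, and let $\cE(\zeta)$ be the sum of the moduli of the transforms of these terms and of their conjugates. For $\Re\zeta>0$, let
$$\ell=\Re\ell_0+\hat k(\zeta),\qquad\hat k(\zeta)=\frac12\int_0^\infty\frac{e^{-\nu\tau_*}}{\zeta+\nu}\,d\nu,\qquad j=\frac{\ell}{\ell^2+(\Im c_0)^2},\qquad\zeta_1=\frac\zeta\Omega .$$
Since $\Re\hat k\ge0$, we have $\Re\ell\ge L/50$ and $|j|\lesssim1/L$. We solve the third equation and its conjugate for the transform of $\Re\tilde U_3$, and then use the other three:
$$\zeta_1\widehat{\tilde U}=(1+j)\widehat{\tilde U}_2+O\big((1+|\zeta_1|)\cE\big),\qquad\zeta_1\widehat{\tilde U}_2=-\widehat{\tilde U}+O(\cE).$$
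We claim that
\begin{equation}\label{symbol}
|\zeta_1^2+1+j|\gtrsim L^{-2}(1+|\zeta_1|^2)\qquad\text{for }\Re\zeta>0 .
\end{equation}
This is clear if $|\zeta_1^2+1|\ge\frac12$. Otherwise $|\Im\zeta|\sim|\zeta|\sim\Omega$, and by symmetry we may assume $\Im\zeta>0$. Then $\Im(\zeta_1^2)>0$ and $|\ell|\sim L$. Since $\Omega\tau_*\le1$,
$$-\Im\ell=\frac12\int_0^\infty\frac{e^{-\nu\tau_*}\Im\zeta}{|\zeta+\nu|^2}\,d\nu\gtrsim1 .$$
Therefore
$$\Im j=-|j|^2\Big(1-\frac{(\Im c_0)^2}{|\ell|^2}\Big)\Im\ell\gtrsim L^{-2}.$$
This has the same sign as $\Im(\zeta_1^2)$, which expresses the damping and proves \eqref{symbol}. Hence the transforms of $\tilde U$ and $\tilde U_2$ extend analytically to $\Re\zeta>0$ and are $O(L^2\cE)$ there. By the Paley--Wiener theorem,
$$\|U\|_{L^2(t_0-\tau_w,t_0)}+\|U_2\|_{L^2(t_0-\tau_w,t_0)}\lesssim L^C\omega h^\kappa\tau_w^{1/2}.$$

\step{4}{Conclusion.}
Let $\tau=h^{1+\kappa/2}$. On $[t_0-\tau,t_0]$, $U$ varies by $O(\tau^\theta)$ by \eqref{hold}, and $U_2$ varies by $O(\Omega\tau\omega)$. Averaging over this interval gives
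$$|U(t_0)|+|U_2(t_0)|\lesssim\tau^\theta+\omega h^{\kappa/2}+L^C\omega h^\kappa\Big(\frac{\tau_w}\tau\Big)^{1/2}\lesssim h^{\theta+\theta\kappa/2}+L^Ch^{\theta-\theta\kappa+\kappa/4}.$$
Since $\theta=1/50$, the lemma follows. \qed

\subsection{End of the proof}

\pf{Theorem \ref{main}}
We return to the original units. By Lemma \ref{virial}, $T<\infty$. By Proposition \ref{boot}, all the above estimates hold on $[0,T)$. Part 1 and the bound $\la\le e^{-c/\alpha}\mu$ follow from \eqref{decomp}, \eqref{trap} and $|b|\le h^{1+\theta}$.

\step{1}{The wide bubble collapses.}
Suppose that $T-t'\le\tau_0\mu(t')^2/4$ for some $t'\in[0,T)$. By \eqref{mucomp}, every $t_0\in[t',T)$ satisfies $t_0-t'\le\tau_0\mu(t_0)^2$. Then \eqref{hold} gives $\la(t_0)\gtrsim\la(t')$. So $\|\nabla u\|_{L^2}\lesssim1/\la$ stays bounded up to $T$, a contradiction. Hence $\mu(t)^2\le4(T-t)/\tau_0$, and part 2 is proved.

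\step{2}{The concentrated mass.}
Fix $R>0$. Let $\chi,\tilde\chi$ be smooth with $\chi^2+\tilde\chi^2=1$, $\chi=1$ for $r\le R/2$ and $\chi=0$ for $r\ge R$. By the exterior radial bound,
$$\int(1-\chi^4)|w|^4\lesssim\|\tilde\chi w\|_{L^\infty}^2\le C_R\|\nabla(\tilde\chi w)\|_{L^2}.$$
Hence
$$E(\chi w)\le E(w)-\frac12\|\nabla(\tilde\chi w)\|_{L^2}^2+C_R\|\nabla(\tilde\chi w)\|_{L^2}+C_R\le E(w)+C_R .$$
With \eqref{Ediff}, this gives $\mu^2E(\chi w)\le CL^{-2}+C_R\mu^2$. Since $\mu\to0$, \eqref{trap} shows that $\|\nabla(\chi w)\|_{L^2}\sim1/\mu$ for $t$ close to $T$.

Let $d=M(\chi w)-M(Q)$. The proof of \eqref{hole} applies to $\chi w$, which equals $w$ near the origin. Together with \eqref{GN}, it gives
$$\frac1L\lesssim d_++\frac1{L^2}+C_R\mu^2,\qquad d_-\lesssim\frac1{L^2}+C_R\mu^2 .$$
So $d\ge c/L-C_R\mu^2$. Since $|n|\lesssim\eta^2\ll1/L$ and $\la\to0$,
$$\int_{|x|\le R}|u|^2\ge M(\chi u)=2M(Q)+d+n+o(1)\ge2M(Q)-o(1)\qquad\text{as }t\to T .$$
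This is part 3, and Theorem \ref{main} is proved. \qed

\end{document}
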